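\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\supp}{\operatorname{supp}}

\title{A geometric criterion on the observability of Schr\"odinger equations on integrable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a condition on the geodesic flow, weaker than geometric control, under which the
Schr\"odinger equation on a closed surface is observable in every positive time. It is also
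necessary, however long the observation time, when the flow is integrable and each singular
leaf is asymptotic to a single closed geodesic. As applications, we determine all continuous
observing weights on ellipsoids and on generic surfaces of revolution.
\end{abstract}

\section{Introduction}

Whether the Schr\"odinger equation can be observed, controlled and stabilized from part of a
compact manifold depends on the geodesic flow, but the dependence is understood in only a few
geometries. The geometric control condition is always sufficient \cite{Lebeau}, and it is
necessary on Zoll manifolds \cite{Macia09, Macia11}. On flat tori \cite{AM, BZ12, Jaffard} and
on negatively curved surfaces \cite{DJN, Jin}, every nonempty open set suffices. In the disk,
the decisive requirement is contact with the boundary \cite{ALM}. A general integrable surface
combines several of these behaviours, and we know of no necessary and sufficient condition for
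such surfaces, even for an ellipsoid. The purpose of this paper is to supply one.

\subsection{Notation}
Let $\T:=\R/2\pi\Z$ and $D:=-\ii\nabla$. For a Riemannian surface $M$, let $\pi:T^*M\to M$ be
the projection, $p$ the squared length of a covector, $\Phi_t$ the Hamiltonian flow of $p$, and
$S^*M:=\{p=1\}$. Orbits of $\Phi_t$ in $S^*M$, as well as their projections, are called
geodesics. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$ in the space
variables, and $\|\cdot\|$ also denotes the corresponding operator norm.

We use the semiclassical calculus of \cite{Zworski}, identifying functions with half-densities
through the Riemannian volume. An operator $Q$ \emph{has symbol $q$ to second order} if its
Weyl symbol in each chart is $q+O(h^2)$, with all derivatives. This notion does not depend on
the charts, and $-h^2\Delta$ has symbol $p$ to second order. For $q\in C_c^\infty(T^*M)$ we put
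$\Op_h(q):=\sum_j\psi_j\,q^w\,\psi_j$, where the real functions $\psi_j$ are supported in
charts, $\sum_j\psi_j^2=1$, and $q^w$ is the Weyl quantization in the $j$-th chart. This
operator has symbol $q$ to second order.

\subsection{Control problem}
We study the system
\begin{equation}\label{system}
   \ii y'(t)=Ay(t)+a\,u(t),\quad t>0,
\end{equation}
with state $y(t)\in L^2(M)$ and control $u\in L^2(0,T;L^2(M))$. Our standing assumptions are:
\begin{enumerate}
\item[$(A_1)$] $M$ is a smooth, connected, compact Riemannian surface without boundary, and
$A=-\Delta+V$, with domain $H^2(M)$ and $V\in C(M;\R)$.
\item[$(A_2)$] The weight $a$ belongs to $C(M;[0,+\infty))$.
\end{enumerate}

\begin{definition}
System \eqref{system} is observable in time $T>0$ if there is $C>0$ such that
\begin{equation}\label{obs}
   \|\varphi\|^2\le C\int_0^T\|a\,e^{-\ii tA}\varphi\|^2\,dt
   \quad\mbox{for }\varphi\in L^2(M).
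\end{equation}
\end{definition}

By duality, \eqref{obs} is equivalent to exact controllability in time $T$. The
\emph{uncontrolled set}
\[
   K_a:=\{\rho\in S^*M:\ a(\pi\Phi_t\rho)=0\mbox{ for all }t\in\R\}
\]
is compact and invariant. The geometric control condition says that $K_a=\emptyset$.

\subsection{Motivation and novelty}
{\bf Motivation.} Observability has the following well-known reformulations.

\begin{lemma}\label{known} (\cite{Liu}, \cite[Theorem 5.1]{Miller})
Under $(A_1)$ and $(A_2)$, these statements are equivalent:
\begin{enumerate}
\item[$(a)$] System \eqref{system} is observable in some time.
\item[$(b)$] The semigroup generated by $-\ii A-a^2$ is exponentially stable.
\item[$(c)$] There is $C>0$ such that
\[
   \|\varphi\|^2\le C\big(\|(A-\lambda)\varphi\|^2+\|a\varphi\|^2\big)
   \quad\mbox{for }\lambda\in\R,\ \varphi\in H^2(M).
\]
\end{enumerate}
\end{lemma}

None of them can be read off from a picture of $M$ and $a$. Nor is it enough to ask whether
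$K_a$ is empty. A single uncontrolled closed geodesic is harmless on the flat torus and rules
out observability on the round sphere, although both flows are integrable. {\it Which
uncontrolled geodesics can an integrable surface tolerate?}

\vskip 5pt
\noindent{\bf Novelty.} The answer is: exactly the closed geodesics that lie on a twisting
invariant torus, provided that the weight sees some other point of this torus. The criterion is
global, takes the singular leaves into account, and is both necessary and sufficient. We assume
no convexity of the Hamiltonian in the action variables, and no operator commuting with $A$.

\subsection{Main results}
We first recall some notions from Hamiltonian mechanics (see \cite{Arnold, BF}).

\begin{definition}\label{def-torus}
$(i)$ A set $\cT\subset S^*M$ is a Liouville torus if there are an open disk $B\subset\R^2$
centered at $0$ and a symplectic diffeomorphism $\kappa$ from $\T^2\times B$ onto an open subset
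of $T^*M\setminus 0$ such that
\[
   \kappa(\T^2\times\{0\})=\cT,\qquad p(\kappa(z,I))=H(I)
\]
for a function $H$ of $I$ alone. We write $z=(x,y)$ and $I=(\xi,\eta)$.

$(ii)$ The torus $\cT$ is resonant if its geodesics are closed. After a change of coordinates
in $GL_2(\Z)$, we then have
\begin{equation}\label{adapted}
   \partial_\xi H(0)\neq0,\qquad \partial_\eta H(0)=0,
\end{equation}
and we call such a chart adapted.

$(iii)$ A resonant torus is twisting if $\partial_\eta^2H(0)\neq0$ in an adapted chart.

$(iv)$ The weight $a$ satisfies (TCC) if every point of $K_a$ lies on a twisting resonant torus
that is not contained in $K_a$.
\end{definition}

\begin{remark}\label{rem-twist}
We add three comments on Definition \ref{def-torus}.
\begin{enumerate}
\item[$(i)$] (TCC) stands for `twist control condition'.
\item[$(ii)$] In an adapted chart, the return map to $\{x=0\}$ within $S^*M$ is
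$(y,\eta)\mapsto(y\pm2\pi\,\partial_\eta H/\partial_\xi H,\eta)$. Hence $\cT$ is twisting exactly
when the linear Poincar\'e map of its geodesics differs from the identity. Equivalently, the
rotation number has nonzero derivative across $\cT$.
\item[$(iii)$] On a nonresonant torus every geodesic is dense. If such a torus meets $K_a$, it is
therefore contained in $K_a$.
\end{enumerate}
\end{remark}

Given a smooth first integral $f$ of the flow on $S^*M$, we call the connected components of its
level sets \emph{leaves}. By the Liouville--Arnold theorem, a leaf without critical points of $f$
is a Liouville torus. Our integrability assumption is:
\begin{enumerate}
\item[$(A_3)$] There is a first integral $f\in C^\infty(S^*M;\R)$ such that each leaf $L$ is
either a Liouville torus or has the following property: for some closed geodesic
$\Gamma_L\subset M$, the forward limit set of every point of $L$ projects onto $\Gamma_L$. Leaves
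of the second kind are called singular.
\end{enumerate}

The first theorem characterizes observability on these surfaces.

\begin{theorem}\label{main1}
Under $(A_1)$--$(A_3)$, these statements are equivalent:
\begin{enumerate}
\item[$(i)$] System \eqref{system} is observable in some time.
\item[$(ii)$] System \eqref{system} is observable in every time $T>0$.
\item[$(iii)$] The weight $a$ satisfies (TCC).
\item[$(iv)$] Every leaf that meets $K_a$ is a twisting resonant torus and is not contained in
$K_a$.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{main1} calls for several comments.
\begin{enumerate}
\item[$(i)$] Under $(A_3)$ there is never a positive minimal control time, and observability does
not depend on $V$. The theorem also characterizes properties $(b)$ and $(c)$ of Lemma
\ref{known}.
\item[$(ii)$] On an ellipsoid with three distinct axes, the criterion is that $a$ vanishes
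identically on none of the three principal ellipses. On a non-spherical ellipsoid of revolution,
it is that $a$ does not vanish identically on the equator (see Section \ref{sec-app}).
\item[$(iii)$] Assumption $(A_3)$ allows elliptic, hyperbolic and degenerate critical geodesics.
It excludes leaves that connect two geometrically distinct critical geodesics, such as two
neighbouring necks of equal radius on a surface of revolution. For these surfaces we prove only
the sufficiency of (TCC). The continuity of $a$ is also used in an essential way.
\end{enumerate}
\end{remark}

The sufficiency needs no global integrability.

\begin{theorem}\label{main2}
Assume $(A_1)$ and $(A_2)$. If $a$ satisfies (TCC), then system \eqref{system} is observable in
every time $T>0$.
\end{theorem}

\subsection{Related works}
\begin{itemize}
\item The closest work is that of N. Anantharaman, C. Fermanian-Kammerer and F. Maci\`a
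\cite{AFM}. They describe the semiclassical measures of $H(hD)$, with perturbations of order
$h^2$, on tori of any dimension. They prove semiclassical observability estimates where the
Hessian of $H$ is definite, and they point out that such results carry over to quantum integrable
systems through normal forms. This theory is local near regular tori. Earlier, J. Wunsch
\cite{Wunsch} showed that twist prevents quasimodes from concentrating on a single closed orbit
of a resonant torus. The role of twist comes from these papers. What we add is an exact global
criterion on the surface.

\item Our analysis near a resonant torus averages along the closed geodesics and arrives at a
Schr\"odinger equation on the circle. This is the method of N. Burq and M. Zworski \cite{BZ12}
and of Anantharaman and Maci\`a \cite{AM} for flat tori. The reduction to high frequencies goes
back to G. Lebeau \cite{Lebeau} and to \cite{BZ04}. The normal form is taken from M. Hitrik and
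J. Sj\"ostrand \cite{HS}.

\item For the flat two-torus and for Zoll surfaces of revolution, Theorem \ref{main1} agrees with
\cite{BZ12, Jaffard} and \cite{Macia11}. The disk, treated by Anantharaman, M. L\'eautaud and
Maci\`a \cite{ALM}, has a boundary and lies outside our setting. Concentration on an unstable
orbit of an integrable system was studied by Y. Colin de Verdi\`ere and B. Parisse \cite{CP}.
Recent results without geometric control, in flat geometries, include \cite{GK, QD, WX}.
\end{itemize}

\subsection{Plan of this paper}
Section \ref{sec-red} reduces the problem to high frequencies and then to a model on $\T^2$.
Section \ref{sec-proof} contains the proofs of Theorems \ref{main1} and \ref{main2}. Examples are
worked out in Section \ref{sec-app}, and two auxiliary lemmas are proved in Section
\ref{sec-appendix}.

\section{A high-frequency criterion and a model on the torus}\label{sec-red}

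Throughout this section, $(A_1)$ and $(A_2)$ hold and $T>0$ is fixed. We call $(h_n,\varphi_n)$ a
\emph{high-frequency sequence} if
\[
   h_n\to0^+,\qquad \|\varphi_n\|=1,\qquad \|(h_n^2A-1)\varphi_n\|\to0 .
\]
We write $u_n(t):=e^{-\ii tA}\varphi_n$, often abbreviate $h_n$ to $h$, and pass to subsequences
without changing notation.

\begin{proposition}\label{prop-hf}
Suppose that $a\not\equiv0$ and that \eqref{obs} fails. Then some high-frequency sequence
satisfies $\int_0^T\|au_n(t)\|^2dt\to0$.
\end{proposition}

\begin{proof}
Suppose not. Then there are $c>0$ and $\lambda_0\ge1$ such that
\begin{equation}\label{window}
   \int_0^T\|ae^{-\ii tA}\psi\|^2dt\ge c\|\psi\|^2
\end{equation}
whenever $\lambda\ge\lambda_0$ and $\psi$ is spectrally supported in
$[\lambda-\sqrt\lambda,\lambda+\sqrt\lambda]$. Indeed, such a $\psi$ satisfies
$\|(h^2A-1)\psi\|\le h\|\psi\|$ with $h=\lambda^{-1/2}$.

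Take a real $g\in C_c^\infty(-1,1)$ with $\int g^2=1$. For $W>0$, put
\[
   g_\lambda(s):=W^{-1/2}g\Big(\frac{s-\lambda}{W}\Big),\qquad
   k_W(s):=\frac{W}{2\pi}\Big|\int_\R g(\sigma)e^{-\ii Ws\sigma}d\sigma\Big|^2 .
\]
Then $k_W$ is an approximate identity as $W\to\infty$, and
$\int g_\lambda(s)g_\lambda(s')d\lambda=\int k_W(\sigma)e^{\ii\sigma(s-s')}d\sigma$. Expanding
$\varphi$ in eigenfunctions of $A$ gives
\[
   \int_\R\|ae^{-\ii tA}g_\lambda(A)\varphi\|^2d\lambda
   =\int_\R k_W(\sigma)\|ae^{-\ii(t-\sigma)A}\varphi\|^2d\sigma .
\]
Fix $W$ so large that $\|a\|_\infty^2\|k_W*1_{(0,T)}-1_{(0,T)}\|_{L^1}\le c/2$. We integrate the
last identity over $t\in(0,T)$ and apply \eqref{window} for
$\lambda\ge\lambda_1:=\max\{\lambda_0,W^2\}$. With the finite-rank projection
$P:=1_{(-\infty,\lambda_1+W]}(A)$, this yields
\[
   c\big(\|\varphi\|^2-\|P\varphi\|^2\big)\le\int_0^T\|ae^{-\ii tA}\varphi\|^2dt
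   +\frac c2\|\varphi\|^2 .
\]
Since \eqref{obs} fails, the integral on the right tends to zero along a sequence of unit
vectors. A weak limit $\varphi$ of this sequence satisfies $\|P\varphi\|^2\ge1/2$ and
$ae^{-\ii tA}\varphi=0$ on $(0,T)$. By elliptic unique continuation, no eigenfunction of $A$
vanishes on $\{a>0\}$. Lemma \ref{lem-uc} then gives $\varphi=0$, a contradiction.
\end{proof}

Next we attach a measure to a high-frequency sequence, as in \cite{Macia09}.

\begin{lemma}\label{lem-measure}
Along a subsequence, there is a $\Phi_t$-invariant probability measure $\mu$ on $S^*M$ such that
\begin{equation}\label{measure}
   \frac1T\int_0^T\langle\Op_h(q)u_n,u_n\rangle\,dt\to\int q\,d\mu,\qquad
   \frac1T\int_0^T\|au_n\|^2dt\to\int (a\circ\pi)^2d\mu
\end{equation}
for $q\in C_c^\infty(T^*M)$. If $\chi\in C_c^\infty(T^*M\setminus0)$ is real and $\{p,\chi\}=0$,
then
\begin{equation}\label{conserved}
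   \|\Op_h(\chi)\varphi_n\|^2\to\int\chi^2d\mu .
\end{equation}
\end{lemma}

\begin{proof}
The limit exists along a subsequence and is a positive measure, by G\aa rding's inequality. Since
$\|(h^2\Delta+1)u_n(t)\|\to0$ uniformly in $t$, it is a probability measure on $S^*M$, and the
convergence also holds for smooth functions on $M$. Uniform approximation then covers $a^2$.

The integral $\int_0^T\langle[A,\Op_h(q)]u_n,u_n\rangle dt$ is bounded, because its integrand is
$-\ii\frac{d}{dt}\langle\Op_h(q)u_n,u_n\rangle$. Multiplying it by $h$ gives
$\int\{p,q\}d\mu=0$, which is the invariance. Finally, Lemma \ref{lem-cutoff} shows that
$\|\Op_h(\chi)u_n(t)\|=\|\Op_h(\chi)\varphi_n\|+o(1)$ uniformly on $[0,T]$. So \eqref{conserved}
follows from \eqref{measure}.
\end{proof}

We now quote the quantization of action-angle coordinates. Below, `microlocally on a set' means
up to $O(h^\infty)$, after composition with any operator microsupported in a compact subset of
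that set.

\begin{lemma}\label{lem-fio} (\cite[Section 2, Theorem 2.4]{HS})
Let $\kappa$ be as in Definition \ref{def-torus}. After shrinking $B$, there are
$\alpha=\alpha(h)\in[0,1)^2$ and uniformly bounded Fourier integral operators
$U=U_h:L^2(\T^2)\to L^2(M)$ associated with $\kappa$ that have the following properties. Write
$\Op^\T(q):=q^w(z,h(D+\alpha))$.
\begin{enumerate}
\item[$(a)$] $U^*U$ is the identity microlocally on $\T^2\times B$, and $UU^*$ is the identity
microlocally on $\kappa(\T^2\times B)$.
\item[$(b)$] If $Q$ has symbol $q$ to second order, then $U^*QU=\Op^\T(q\circ\kappa+h^2r_h)$
microlocally on $\T^2\times B$, where $r_h$ is bounded in $C^\infty$.
\end{enumerate}
\end{lemma}

In \cite{HS} the operator acts on Floquet periodic functions, whose phases are determined by the
actions and Maslov indices of the torus. We have turned these phases into the shift $\alpha$.
The important point in $(b)$ is that no term of order $h$ appears.

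Let $\cT$ be a resonant torus with an adapted chart $\kappa$. Take
$\chi\in C_c^\infty(B;[0,1])$ with $\chi(0)=1$. Through $\kappa$, we regard $\chi$ as a function
on $T^*M\setminus0$. It satisfies $\{p,\chi\}=0$, and we put $X:=\Op_h(\chi)$. We modify $H$ away
from a neighbourhood of $\supp\chi$ so that $H\in C_c^\infty(\R^2;\R)$, and define
\[
   E_n(k):=h^{-2}H(h(k+\alpha))\quad(k\in\Z^2),
\]
\[
   b(z):=a(\pi\kappa(z,0))^2,\qquad \bar b(y):=\frac1{2\pi}\int_\T b(x,y)\,dx .
\]
Finally, let $\Pi_\varepsilon$ be the orthogonal projection onto the Fourier modes $k$ with
$|h(k+\alpha)|\le\varepsilon$.

\begin{proposition}\label{prop-model}
Let $(h_n,\varphi_n)$ be a high-frequency sequence with measure $\mu$, and suppose that
$\chi^2\mu$ is carried by $\cT$. Along a subsequence, there is $\bar r=\bar r(y)\in C(\T;\R)$
such that the functions
\[
   \tilde v_n(t):=e^{-\ii t(E_n(D)+\bar r)}\,U^*X\varphi_n
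\]
satisfy:
\begin{enumerate}
\item[$(i)$] $\|\tilde v_n(t)\|^2\to\mu(\cT)$;
\item[$(ii)$] $\int_0^T\|(1-\Pi_\varepsilon)\tilde v_n\|^2dt\to0$ for each $\varepsilon>0$;
\item[$(iii)$] $\int_0^T\langle\bar b\,\tilde v_n,\tilde v_n\rangle dt\to
T\int_\cT(a\circ\pi)^2d\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Conclusion $(i)$ follows from \eqref{conserved} and Lemma \ref{lem-fio}$(a)$. For the other two,
we put $v_n(t):=U^*Xu_n(t)$ and proceed in three steps.

\vskip 5pt
\noindent\emph{Step 1. We derive an equation for $v_n$.}

Let $\nu$ be the measure on $\T^2$ that corresponds to $\mu|_\cT$ under $\kappa(\cdot,0)$. If $q$
is bounded with all its derivatives, then $XU\Op^\T(q)U^*X$ has principal symbol
$\chi^2\,q\circ\kappa^{-1}$. By \eqref{measure},
\begin{equation}\label{nu}
   \frac1T\int_0^T\langle\Op^\T(q)v_n,v_n\rangle dt\to\int_{\T^2}q(z,0)\,d\nu(z).
\end{equation}
Applying this to $|q-q(\cdot,0)|^2$, we obtain
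\begin{equation}\label{freeze}
   \Op^\T(q)v_n-q(\cdot,0)v_n\to0\quad\mbox{in }L^2((0,T)\times\T^2).
\end{equation}
In particular, $(ii)$ holds with $v_n$ in place of $\tilde v_n$. Moreover, \eqref{nu} and uniform
approximation of $b$ give
\begin{equation}\label{bv}
   \int_0^T\langle bv_n,v_n\rangle dt\to T\int_\cT(a\circ\pi)^2d\mu .
\end{equation}

By Lemma \ref{lem-cutoff}, $\ii\partial_tv_n=U^*AXu_n+o(1)$. By Lemma \ref{lem-fio},
\[
   U^*(-\Delta)X=\big(E_n(D)+\Op^\T(r_h)\big)U^*X+O(h^\infty).
\]
We may take $r_h$ real, since $\Delta$ is self-adjoint, and supported in a fixed compact set.
Along a subsequence, $r_h\to r$ in $C^\infty$, so \eqref{freeze} applies to this term. If $V$ is
smooth, Lemma \ref{lem-fio} and \eqref{freeze} also show that
$U^*VXu_n-V(\pi\kappa(\cdot,0))v_n\to0$ in $L^2((0,T)\times\T^2)$. This extends to continuous $V$
by uniform approximation. Hence
\begin{equation}\label{eqv}
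   \ii\partial_tv_n=(E_n(D)+r_0)v_n+e_n,\qquad e_n\to0\ \mbox{ in }L^2((0,T)\times\T^2),
\end{equation}
where $r_0:=r(\cdot,0)+V(\pi\kappa(\cdot,0))$ is real and continuous. We let $\bar r$ be the mean
of $r_0$ in $x$.

\vskip 5pt
\noindent\emph{Step 2. We average the weight.}

Let $q=\sum_mq_me^{\ii m\cdot z}$ be a trigonometric polynomial in which every frequency
$m=(m_1,m_2)$ has $m_1\ne0$. By \eqref{adapted}, $m\cdot\nabla H(0)\neq0$. So there are
$\varepsilon,c>0$ such that, for large $n$,
\[
   |E_n(k+m)-E_n(k)|\ge c/h\quad\mbox{if }|h(k+\alpha)|\le\varepsilon\mbox{ and }q_m\ne0 .
\]
The operator $G_n:=\sum_mq_me^{\ii m\cdot z}\,\big(E_n(D+m)-E_n(D)\big)^{-1}\Pi_\varepsilon$
therefore satisfies
\begin{equation}\label{homological}
   \|G_n\|=O(h),\qquad [E_n(D),G_n]=q\,\Pi_\varepsilon .
\end{equation}
Differentiating $\langle G_nv_n,v_n\rangle$ and using \eqref{eqv}, we find
$\int_0^T\langle q\Pi_\varepsilon v_n,v_n\rangle dt=O(h)$. By Step 1, it follows that
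$\int_0^T\langle qv_n,v_n\rangle dt\to0$. Since $b-\bar b$ is a uniform limit of such polynomials
$q$, we may replace $b$ by $\bar b$ in \eqref{bv}.

\vskip 5pt
\noindent\emph{Step 3. We average the potential.}

Given $\delta>0$, choose $q$ as in Step 2 with $\|r_0-\bar r-q\|_\infty\le\delta$, and put
$w_n:=v_n+G_nv_n$. By \eqref{eqv} and \eqref{homological},
\[
   \big(\ii\partial_t-E_n(D)-\bar r\big)w_n=(r_0-\bar r-q)v_n+q(1-\Pi_\varepsilon)v_n+o(1)
\]
in $L^1(0,T;L^2(\T^2))$. Since $w_n-v_n=O(h)$, Duhamel's formula gives
\[
   \limsup_{n\to\infty}\ \sup_{0\le t\le T}\|v_n(t)-\tilde v_n(t)\|\le T\delta .
\]
As $\delta$ is arbitrary, $v_n-\tilde v_n\to0$ in $C([0,T];L^2(\T^2))$. Conclusions $(ii)$ and
$(iii)$ now follow from Steps 1 and 2.
\end{proof}

\section{Proofs of the main theorems}\label{sec-proof}

We begin with the general result.

\begin{proof}[Proof of Theorem \ref{main2}]
Condition (TCC) implies $a\not\equiv0$. Suppose that \eqref{obs} fails for some $T>0$. Take the
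sequence of Proposition \ref{prop-hf}, and let $\mu$ be its measure. Then
$\int(a\circ\pi)^2d\mu=0$. Since $\supp\mu$ is invariant, $\supp\mu\subset K_a$. We reach a
contradiction in four steps.

\vskip 5pt
\noindent\emph{Step 1. We localize near one torus.}

Pick $\rho\in\supp\mu$. By (TCC), $\rho$ lies on a twisting resonant torus $\cT\not\subset K_a$.
Fix an adapted chart. There are an open square $Q\subset\T^2$ and a disk $B_1\subset B$ centered
at $0$ such that $a\circ\pi\circ\kappa>0$ on $Q\times B_1$. In particular, $\bar b\not\equiv0$.

Along the curve $\{H=1\}$, the function $\partial_\eta H/\partial_\xi H$ has a simple zero at
$I=0$. Consider a geodesic with small action $I\neq0$. Each time $x$ makes a full turn, $y$
advances by a fixed nonzero amount that is smaller than the side of $Q$. So this geodesic enters
$Q\times B_1$ and does not belong to $K_a$.

If $\supp\chi$ is small enough, the measure $\chi^2\mu$ is thus carried by $\cT$. It is nonzero
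because $\rho\in\supp\mu$. Proposition \ref{prop-model} now applies, with $\mu(\cT)>0$ and with
limit $0$ in $(iii)$.

\vskip 5pt
\noindent\emph{Step 2. We pass to the circle.}

Choose $\varepsilon_n\to0$ so slowly that Proposition \ref{prop-model}$(ii)$ holds with
$\varepsilon=\varepsilon_n$. The operators $E_n(D)$, $\bar r$, $\bar b$ and $\Pi_\varepsilon$
commute with $D_x$. Hence each of the three quantities in that proposition is a sum over the
Fourier modes $e^{\ii jx}$. For some $j=j_n$, the $j$-th terms of $(ii)$ and $(iii)$ are $o(1)$
times the $j$-th term of $(i)$, and the latter is nonzero. We keep only this mode and normalize
it. Put $\xi_n:=h(j_n+\alpha_1)$. For large $n$ we have $|\xi_n|\le\varepsilon_n$, since
otherwise $\Pi_{\varepsilon_n}$ would annihilate the mode.

Let $c:=\frac12\partial_\eta^2H(0)\neq0$. The implicit function theorem gives $\eta_n\to0$ with
$\partial_\eta H(\xi_n,\eta_n)=0$. Choose $k_n\in\Z$ such that
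$\beta_n:=k_n+\alpha_2-\eta_n/h\in[-\frac12,\frac12]$. We may assume that $\beta_n\to\beta$.
Multiplying the selected mode by $e^{-\ii k_ny}$ and by a phase depending only on $t$, we obtain
$w_n\in C([0,T];L^2(\T))$ with $\|w_n(t)\|=1$ and
\begin{equation}\label{1d}
   \ii\partial_tw_n=(F_n(D)+\bar r)w_n,\qquad
   F_n(k):=\frac{H(\xi_n,\eta_n+h(k+\beta_n))-H(\xi_n,\eta_n)}{h^2}.
\end{equation}
For each fixed $\varepsilon>0$, these functions satisfy
\begin{equation}\label{1dsmall}
   \int_0^T\langle\bar bw_n,w_n\rangle dt\to0,\qquad
   \int_0^T\|1_{\{|hD|>\varepsilon\}}w_n\|^2dt\to0 .
\end{equation}

\vskip 5pt
\noindent\emph{Step 3. We show that the low modes of $w_n$ tend to zero.}

For each $k$, we have $F_n(k)\to c(k+\beta)^2$. By \eqref{1d}, the $k$-th Fourier coefficient of
$w_n$ is Lipschitz in $t$, uniformly in $n$. Along a subsequence, every coefficient therefore
converges uniformly on $[0,T]$, and $w_n(t)$ converges weakly to some $w(t)$. Passing to the limit
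in \eqref{1d} and \eqref{1dsmall}, we get
\[
   w(t)=e^{-\ii t\Lambda}w(0),\qquad \Lambda:=c(D+\beta)^2+\bar r,\qquad
   \bar b\,w(t)=0\ \mbox{ on }(0,T).
\]
An eigenfunction of $\Lambda$ solves a second-order ordinary differential equation, so it cannot
vanish on the nonempty open set $\{\bar b>0\}$. Lemma \ref{lem-uc} gives $w=0$. Thus, for each
$N$,
\begin{equation}\label{low}
   \sup_{0\le t\le T}\|1_{\{|D|\le N\}}w_n(t)\|\to0 .
\end{equation}

\vskip 5pt
\noindent\emph{Step 4. We show that the high modes equidistribute.}

Fix $\varepsilon>0$ such that $|\partial_\eta^2H(I)|\ge|c|$ for $|I|\le3\varepsilon$. Let
$l\in\Z\setminus\{0\}$ and $N\ge2|l|+2$. Suppose that $N<|k|\le\varepsilon/h$ and that $n$ is
large. For real $s$ between $k$ and $k+l$, the derivative $F_n'(s)$ has constant sign, and
$|F_n'(s)|\ge|c|\,|s+\beta_n|\ge|c|N/2$. Hence $|F_n(k+l)-F_n(k)|\ge|c|N/2$.

Put $P_n:=1_{\{N<|D|\le\varepsilon/h\}}$ and
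$G_n:=e^{\ii ly}\big(F_n(D+l)-F_n(D)\big)^{-1}P_n$. Then
\[
   \|G_n\|\le\frac{2}{|c|N},\qquad [F_n(D),G_n]=e^{\ii ly}P_n .
\]
By \eqref{1d}, $\frac{d}{dt}\langle G_nw_n,w_n\rangle=\ii\langle[F_n(D)+\bar r,G_n]w_n,w_n\rangle$.
Integrating this identity yields
\[
   \Big|\int_0^T\langle e^{\ii ly}P_nw_n,w_n\rangle dt\Big|
   \le\frac{4(1+T\|\bar r\|_\infty)}{|c|N}.
\]
By \eqref{1dsmall} and \eqref{low}, $(1-P_n)w_n\to0$ in $L^2((0,T)\times\T)$. Letting first
$n\to\infty$ and then $N\to\infty$, we obtain $\int_0^T\langle e^{\ii ly}w_n,w_n\rangle dt\to0$
for every $l\ne0$. Approximating $\bar b$ uniformly by trigonometric polynomials, we conclude
that
\[
   \int_0^T\langle\bar bw_n,w_n\rangle dt\to\frac T{2\pi}\int_\T\bar b(y)\,dy>0 .
\]
This contradicts \eqref{1dsmall} and proves the theorem.
\end{proof}

We turn to the characterization.

\begin{proof}[Proof of Theorem \ref{main1}]
The implications $(iv)\Rightarrow(iii)$ and $(ii)\Rightarrow(i)$ are immediate, and
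$(iii)\Rightarrow(ii)$ is Theorem \ref{main2}. It remains to prove $(i)\Rightarrow(iv)$. Assume
that \eqref{obs} holds with some $T$ and $C$. By \eqref{measure}, the measure of every
high-frequency sequence satisfies
\begin{equation}\label{lower}
   \int(a\circ\pi)^2d\mu\ge(CT)^{-1}.
\end{equation}
Let $L$ be a leaf containing a point $\rho\in K_a$.

\vskip 5pt
\noindent\emph{Step 1. We prove that $L$ is a resonant torus and that $L\not\subset K_a$.}

Extend $f$ to $T^*M\setminus0$ as a homogeneous function of degree zero, so that $\{p,f\}=0$. For
$0<\varepsilon<1$, let $W_\varepsilon$ be the connected component containing $L$ of the invariant
open set
\[
   \{|p-1|<\varepsilon,\ |f-f(\rho)|<\varepsilon\}.
\]
The sets $\overline{W_\varepsilon}$ are nested, compact and connected. Their intersection is
therefore a connected subset of $\{p=1,\ f=f(\rho)\}$, and so it equals $L$. Take
$\psi\in C_c^\infty((-1,1);[0,1])$ with $\psi(0)=1$, and put
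\[
   \chi_\varepsilon:=1_{W_\varepsilon}\,\psi\Big(\frac{p-1}\varepsilon\Big)\,
   \psi\Big(\frac{f-f(\rho)}\varepsilon\Big).
\]
This function is smooth, compactly supported and invariant, and $\chi_\varepsilon(\rho)=1$.

Let $\varphi_n$ be normalized coherent states centered at $\rho$. They form a high-frequency
sequence, and $\|\Op_h(\chi_\varepsilon)\varphi_n\|\to1$. By \eqref{conserved},
$\int\chi_\varepsilon^2d\mu=1$ for every $\varepsilon$. Hence $\mu$ is carried by $L$, and
\eqref{lower} shows that $L\not\subset K_a$.

Suppose that $L$ is singular. The forward limit set of $\rho$ lies in $K_a$, so $a=0$ on
$\Gamma_L$. By Poincar\'e's recurrence theorem, $\mu$-almost every point belongs to its own
forward limit set, and therefore projects into $\Gamma_L$. This contradicts \eqref{lower}. Thus
$L$ is a Liouville torus, and it is resonant by Remark \ref{rem-twist}$(iii)$.

\vskip 5pt
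\noindent\emph{Step 2. We prove that $L$ is twisting.}

Take an adapted chart and suppose that $\partial_\eta^2H(0)=0$. We first claim that
\begin{equation}\label{mixed}
   \partial_\xi\partial_\eta H(0)=0 .
\end{equation}
Let $I(s)=(\xi(s),\eta(s))$ be the action of the rescaled covector $(1+s)\rho$. For small $s$, the
orbit of this covector is closed and is homotopic in the chart to the orbit of $\rho$. Its total
displacement in $y$ is therefore zero, which means that $\partial_\eta H(I(s))=0$. Also
$H(I(s))=(1+s)^2$, so $\xi'(0)\ne0$ by \eqref{adapted}. Differentiating
$\partial_\eta H(I(s))=0$ at $s=0$ proves \eqref{mixed}.

Let $g=g(y)$ be smooth with $\|g\|_{L^2(\T^2)}=1$, and put $\varphi_n:=Ug/\|Ug\|$ for a sequence
$h_n\to0$. The function $g$ is microlocalized on $\{I=0\}$. By Lemma \ref{lem-fio},
$\|Ug\|\to1$, the sequence $(h_n,\varphi_n)$ is a high-frequency sequence, and
$U^*X\varphi_n=g+o(1)$ for every cutoff $\chi$ as in Proposition \ref{prop-model}. By
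\eqref{conserved}, its measure $\mu$ is carried by $L$, so that proposition applies.

By \eqref{adapted}, \eqref{mixed} and Taylor's formula,
\[
   E_n(0,k)=\lambda_n+O\big(h(1+|k|)^3\big)\quad\mbox{for }k\in\Z,\qquad
   \lambda_n:=h^{-2}H(h\alpha_1,0).
\]
If $\bar r$ is smooth, then $e^{-\ii t(\lambda_n+\bar r)}g$ solves the equation of $\tilde v_n$ up
to an error $O(h)$. Duhamel's formula gives
\[
   \sup_{0\le t\le T}\big\|\tilde v_n(t)-e^{-\ii t(\lambda_n+\bar r)}g\big\|\to0 .
\]
The same holds for continuous $\bar r$, by uniform approximation. Proposition
\ref{prop-model}$(iii)$ and \eqref{lower} now give
\[
   \int_{\T^2}\bar b\,|g|^2dz=\int(a\circ\pi)^2d\mu\ge(CT)^{-1}.
\]
The geodesic through $\rho$ is a circle $\{y=y_0,\ I=0\}$, and it lies in $K_a$. Hence
$\bar b(y_0)=0$, and the last inequality fails when $g$ is supported close enough to $y_0$. So $L$
is twisting, and $(iv)$ holds.
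\end{proof}

\section{Applications}\label{sec-app}

In this section $V$ and $a$ are continuous, as before. By Theorem \ref{main1}, the word
`observable' may be read as `in some time' or as `in every time'.

\subsection{Surfaces of revolution}
Let $M$ be a sphere or a torus with a smooth metric $ds^2+R(s)^2d\phi^2$. Suppose that $R$ has
finitely many critical points and that their critical values are distinct. The corresponding
circles are closed geodesics, which we call critical parallels.

\begin{theorem}\label{thm-rev}
System \eqref{system} is observable if and only if $a$ vanishes identically neither on a critical
parallel nor on another closed geodesic whose linear Poincar\'e map is the identity.
\end{theorem}

\begin{proof}
Take for $f$ the Clairaut integral $p_\phi$. Its critical points on $S^*M$ are the lifts of the
critical parallels. A leaf that contains a critical point contains exactly one such lift. Modulo
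rotations, this leaf is a compact connected set of the form $p_s^2=1-f^2/R(s)^2$ with a single
equilibrium, and every orbit on it converges to that equilibrium. So $(A_3)$ holds, and a singular
leaf meets $K_a$ exactly when $a$ vanishes on its critical parallel.

Every other leaf is a Liouville torus that projects onto a component of $\{R\ge|f|\}$. This
component contains a critical parallel, namely the one where $R$ is largest. If $a$ vanishes
identically on no critical parallel, then no torus is contained in $K_a$. The assertion now
follows from Theorem \ref{main1}$(iv)$ and Remark \ref{rem-twist}.
\end{proof}

\subsection{Spheroids and a perturbation of the round sphere}
Let $\theta$ be the latitude, and let $m$ be a positive smooth function on $[0,1]$ with $m(0)=1$.
We equip the sphere with the metric
\[
   m(\cos^2\theta)^2\,d\theta^2+\cos^2\theta\,d\phi^2 .
\]
Its only critical parallel is the equator. The choice $m(w)=(1+(d^2-1)w)^{1/2}$ gives the
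ellipsoid with semi-axes $1,1,d$.

\begin{theorem}\label{thm-spheroid}
$(i)$ On the ellipsoid with semi-axes $1,1,d$, where $d\neq1$, system \eqref{system} is observable
if and only if $a$ does not vanish identically on the equator.

$(ii)$ Let $m(w)=1+\varepsilon w(2w-1)$ with $0<|\varepsilon|<1$. Then system \eqref{system} is
observable if and only if $a$ vanishes identically neither on the equator nor on any closed
geodesic through the poles.
\end{theorem}

\begin{proof}
Consider a geodesic with Clairaut constant $c\in(-1,1)$. We use Bessel's substitution
$\sin\theta=\sqrt{1-c^2}\sin\sigma$, under which
\[
   w:=\cos^2\theta=\cos^2\sigma+c^2\sin^2\sigma,\qquad \frac{d\phi}{d\sigma}=\frac{c\,m(w)}{w}.
\]
For $c\ne0$ we have $\int_0^{2\pi}c\,w^{-1}d\sigma=\pm2\pi$. So the return map for northward
crossings of the equator is $(\phi,c)\mapsto(\phi+\Omega(c),c)$, where
\[
   \Omega(c):=\int_0^{2\pi}c\,\frac{m(w)-1}{w}\,d\sigma .
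\]
By continuity this also holds at $c=0$. A resonant torus is twisting exactly when
$\Omega'(c)\ne0$.

In case $(i)$, $\Omega(c)=(d^2-1)\int_0^{2\pi}c\,(1+m)^{-1}d\sigma$, and
\[
   \partial_c\Big(\frac c{1+m}\Big)=\frac{1+m-(d^2-1)c^2m^{-1}\sin^2\sigma}{(1+m)^2}.
\]
This is clearly positive if $d<1$. It is also positive if $d>1$, because then
$(d^2-1)c^2\sin^2\sigma\le m^2-1$. So $\Omega'$ never vanishes.

In case $(ii)$, $\Omega(c)=2\pi\varepsilon c^3$. The only resonant torus that is not twisting is
$\{c=0\}$, which consists of the geodesics through the poles. Both assertions follow from Theorem
\ref{thm-rev}.
\end{proof}

\subsection{The ellipsoid with three distinct axes}
Let $0<d_1<d_2<d_3$ and $M:=\{\sum_jx_j^2/d_j=1\}\subset\R^3$. Denote the principal ellipses by
$\Gamma_j:=M\cap\{x_j=0\}$.

\begin{theorem}\label{thm-jacobi}
System \eqref{system} is observable if and only if $a$ vanishes identically on none of
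$\Gamma_1,\Gamma_2,\Gamma_3$.
\end{theorem}

\begin{proof}
We use Jacobi's description of the geodesics (see \cite[Section 3.5]{Klingenberg}). Put
$P(s):=\prod_j(s-d_j)$. In elliptic coordinates $s_1\in[d_1,d_2]$ and $s_2\in[d_2,d_3]$, the
metric is
\[
   \frac{s_2-s_1}{4}\Big(\frac{s_1\,ds_1^2}{|P(s_1)|}+\frac{s_2\,ds_2^2}{|P(s_2)|}\Big).
\]
The separation constant is a smooth first integral $f:S^*M\to[d_1,d_3]$, with the following
leaves.
\begin{itemize}
\item The levels $d_1$ and $d_3$ consist of the lifts of $\Gamma_1$ and of $\Gamma_3$.
\item The level $d_2$ consists of the geodesics through the umbilics, and each of them is
asymptotic to $\Gamma_2$.
\item Every other level $\gamma$ is regular and consists of Liouville tori. These project onto the
band $\{s_1\le\gamma\}\supset\Gamma_1$ if $\gamma<d_2$, and onto the band
$\{s_2\ge\gamma\}\supset\Gamma_3$ if $\gamma>d_2$.
\end{itemize}
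So $(A_3)$ holds. By Theorem \ref{main1}$(iv)$, it is enough to show that the rotation number has
nonzero derivative at each regular value $\gamma$.

Put $\varrho(s):=|s|^{1/2}|P(s)(s-\gamma)|^{-1/2}$ and
\[
   J_0:=\int_{-\infty}^0\varrho\,ds,\qquad
   J_1:=\int_{d_1}^{\min\{\gamma,d_2\}}\varrho\,ds,\qquad
   J_2:=\int_{\max\{\gamma,d_2\}}^{d_3}\varrho\,ds .
\]
After the time change $d\tau=dt/(s_2-s_1)$, the motions in $s_1$ and $s_2$ decouple. Their periods
are constant multiples of $J_1$ and $J_2$, so the rotation number is a nonzero constant multiple
of $J_1/J_2$.

The function $s^{1/2}(P(s)(s-\gamma))^{-1/2}$ has a holomorphic branch in the upper half-plane
that is positive on $(d_3,+\infty)$ and is $O(|s|^{-3/2})$ at infinity. Its integral over $\R$
therefore vanishes. Its boundary values are $\ii\varrho$ on the intervals defining $J_0$ and
$J_1$, are $-\ii\varrho$ on the interval defining $J_2$, and are real elsewhere. Taking imaginary
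parts gives
\begin{equation}\label{cauchy}
   J_2=J_0+J_1 .
\end{equation}

If the interval defining $J_i$ does not have $\gamma$ as an endpoint, then
$-2\partial_\gamma\log J_i$ is the mean of $(\gamma-s)^{-1}$ over that interval, with weight
$\varrho$. For $i=0$, this mean lies in $(0,1/\gamma)$. For $\gamma>d_2$ and $i=1$, it exceeds
$1/\gamma$, so $\partial_\gamma(J_0/J_1)\neq0$. For $\gamma<d_2$ and $i=2$, it is negative, so
$\partial_\gamma(J_0/J_2)\ne0$. In both cases, \eqref{cauchy} shows that
$\partial_\gamma(J_1/J_2)\neq0$.
\end{proof}

\begin{remark}
Choosing $a$ with $\{a>0\}=\omega$, we see that an open subset $\omega$ of this ellipsoid controls
the Schr\"odinger equation in arbitrarily short time as soon as it meets the three principal
ellipses. Two arbitrarily small disks suffice, since any two principal ellipses intersect. If
$\overline\omega$ misses one of the ellipses, then $\omega$ does not control the equation in any
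time.
\end{remark}

\section{Appendix}\label{sec-appendix}

\begin{lemma}\label{lem-uc}
Let $\Lambda$ be a self-adjoint operator with compact resolvent that is bounded above or below.
Let $S$ be a bounded operator that is injective on each eigenspace of $\Lambda$. If
$Se^{-\ii t\Lambda}\varphi=0$ for $t\in(0,T)$, then $\varphi=0$.
\end{lemma}

\begin{proof}
Since $\Lambda$ is semibounded, $t\mapsto Se^{-\ii t\Lambda}\varphi$ extends holomorphically to
the upper or the lower half-plane, continuously up to $\R$. It vanishes on a real interval, so it
vanishes identically by the reflection principle. Let $P_\lambda$ be the projection onto the
eigenspace of an eigenvalue $\lambda$. Then
\[
   SP_\lambda\varphi=\lim_{\tau\to\infty}\frac1\tau\int_0^\tau
   e^{\ii t\lambda}Se^{-\ii t\Lambda}\varphi\,dt=0 .
\]
Hence $P_\lambda\varphi=0$ for every $\lambda$.
\end{proof}

\begin{lemma}\label{lem-cutoff}
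Assume $(A_1)$. If $\chi\in C_c^\infty(T^*M\setminus0)$ and $\{p,\chi\}=0$, then
$\|[A,\Op_h(\chi)]\|\to0$ as $h\to0$. Consequently, $\|[e^{-\ii tA},\Op_h(\chi)]\|\to0$ uniformly
for bounded $t$.
\end{lemma}

\begin{proof}
In each chart, the Weyl symbols of $-h^2\Delta$ and $\Op_h(\chi)$ are $p+O(h^2)$ and
$\chi+O(h^2)$. The Weyl expansion of a commutator contains only odd orders, so the symbol of
$[-h^2\Delta,\Op_h(\chi)]$ is $-\ii h\{p,\chi\}+O(h^3)=O(h^3)$. This commutator is compactly
microlocalized, and therefore $\|[\Delta,\Op_h(\chi)]\|=O(h)$. For smooth $V$ we have
$\|[V,\Op_h(\chi)]\|=O(h)$. For continuous $V$, this norm tends to zero by uniform approximation.
The last assertion follows from Duhamel's formula.
\end{proof}

\end{document}
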